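# Geometric Zabrodin–Wiegmann conjecture for the Laughlin state at filling 1/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the geometric Zabrodin–Wiegmann conjecture for the fractional quantum Hall state at filling $1/3$, on every compact Riemann surface. The logarithm of the norm of the Laughlin state has a complete asymptotic expansion. Its logarithmic term is topological. Its constant term is expressed through Ray–Singer torsions and a theta integral, up to constants that depend only on the topology. Equivalently, the free energy of the non-determinantal Coulomb gas at coupling $\Gamma=6$ contains the predicted terms $-\frac{\chi}{12}\log N+\frac12\log\det\Delta$, and all later terms are integrals of local curvature invariants.

The proof starts from the recent Fock-space inequality for Haldane's pseudopotential. We use it to control the dependence of the partition function on the metric, on the complex structure and on the number of particles.

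## Introduction

This paper concerns the norm of the Laughlin wave function and its relation to analytic torsion.

Shen and Yu [SY] proved a geometric form of the Zabrodin–Wiegmann conjecture [ZW] for integer quantum Hall states, where the norm is computed by a Quillen metric. They left open the fractional case, in which no such interpretation is available. We settle it for Laughlin's original filling fraction $1/3$.

### 0.1 Physical background

For an odd integer $\beta$, the Laughlin state at filling $1/\beta$ is
$$\prod_{i<j}(z_i-z_j)^\beta\, e^{-\sum|z_i|^2/2}.$$
Its squared norm is the partition function of a two-dimensional Coulomb gas at coupling $\Gamma=2\beta$. The gas is determinantal when $\beta=1$. No exact solution is known when $\beta=3$.

Jancovici, Manificat and Pisani [JMP] predicted that, in a fluid phase, the logarithm of the partition function contains the term $-\frac{\chi}{12}\log N$, where $\chi$ is the Euler characteristic. Zabrodin and Wiegmann predicted that the constant term contains a regularised determinant of the Laplacian. On a curved surface, this determinant accounts for the gravitational anomaly of the Hall state [CLW, FK, BR]. These derivations assume that the gas screens charges.

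### 0.2 Mathematical background

We follow the formulation of [SY]. Let $X$ be a compact connected Riemann surface of genus $g$, and put $\chi=2-2g$. Let $L$ be the line bundle of a non-zero effective reduced divisor, and let $E$ be a holomorphic line bundle. Fix a Kähler form $\omega^X$ and Hermitian metrics $h^L,h^E$ with $c_1(L,h^L)=\omega^X$. For large $p$, the space $H^0(X,L^p\otimes E)$ has dimension
$$N_p=p\deg L+\deg E+1-g.$$

Starting from a non-zero $s_0\in\det H(X,E)$ and normalisations along the divisor, Shen and Yu construct an element $s_p\in\det H^0(X,L^p\otimes E)$. Let $S_p$ be the Slater determinant of any basis whose exterior product is $s_p$. Set
$$Z_{\beta,p}=\frac1{N_p!}\int_{X^{N_p}}|S_p|^{2\beta}\Big(\frac{\omega^X}{2\pi}\Big)^{\otimes N_p}.$$
The geometric Zabrodin–Wiegmann conjecture asks for an expansion of $\log Z_{\beta,p}$ whose constant term involves spectral invariants.

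By [SY, Theorems 0.1 and 3.3], $\log Z_{1,p}$ has a complete expansion in the functions $p^j$ and $p^j\log p$, which begins
$$\begin{aligned}\log Z_{1,p}={}&a_2p^2-\frac{\deg L}{2}\,p\log p+a_1p-\Big(\frac\chi3+\frac{\deg E}2\Big)\log p\\&+\log|s_0|^2+2\tau(\omega^X,h^E)-\frac{\deg E}{2}-C_0\chi+O\Big(\frac{\log p}p\Big).\end{aligned}\tag{0.1}$$
Here $a_2,a_1$ are explicit, $C_0=\zeta'(-1)+\frac{\log2\pi}{12}+\frac7{24}$, and $\tau(\omega^X,h^E)=-\frac12\log\det\Box^E$ is the Ray–Singer torsion.

### 0.3 Main results

Let $J=\mathrm{Pic}^{g-1}(X)$, with its invariant probability measure. Let $\vartheta$ be a section defining the theta divisor $\Theta\subset J$. Give $\mathcal O(\Theta)$ a metric with translation-invariant curvature. If $g=0$, then $J$ is a point and $\vartheta=1$. Write $\tau(\omega^X)$ for the torsion of the trivial line bundle.

**Theorem 0.1.** *There are an absolute constant $\kappa$ and constants $c_g$, depending only on the genus, with the following property. For all data as above, $\log Z_{3,p}$ has a complete asymptotic expansion in the functions $p^j$ and $p^j\log p$, and*
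$$\log Z_{3,p}=3a_2p^2+\frac{\deg L}{2}\,p\log p+(3a_1+\kappa\deg L)\,p+\Big(\frac\chi6+\frac{\deg E}2\Big)\log p+a_0'+O\Big(\frac{\log p}p\Big),$$
*where*
$$a_0'=3\log|s_0|^2+6\tau(\omega^X,h^E)+2\tau(\omega^X)+\log\frac{\int_J\|\vartheta\|^6}{\big(\int_J\|\vartheta\|^2\big)^3}+\log\deg L+\Big(\kappa+\frac12\Big)\deg E+c_g.$$

In particular, the dependence of the constant term on the metrics, on the line bundles and on the complex structure is completely determined.

We deduce this from a theorem about the Coulomb gas. Let $\gamma$ be a Riemannian metric on a closed connected oriented surface, with area form $\sigma$ and distance $d$. Put $dd^c=\frac i{2\pi}\partial\bar\partial$ and define $\Delta$ by $(\Delta u)\sigma=-dd^cu$. Thus $4\pi\Delta$ is the non-negative Laplace–Beltrami operator. We write $\det\Delta$ for the zeta-regularised product of its non-zero eigenvalues.

Let $G$ be the Green function of $\Delta$ with zero mean, and let
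$$R(x)=\lim_{y\to x}\big(G(x,y)+\log d(x,y)^2\big).$$
If the area of $\gamma$ is an integer $N$, set
$$Z_\beta(\gamma)=\frac1{N!}\int\exp\Big(-\beta\sum_{i<j}G(z_i,z_j)-\frac\beta2\sum_iR(z_i)\Big)\sigma^{\otimes N}.$$

A *local invariant of weight $k$* is a natural polynomial expression in the Gauss curvature and its covariant derivatives, with $k$ derivatives in total. The curvature counts as two derivatives. We use the same term when further functions or tensors are involved.

**Theorem 0.2.** *Let $\beta\in\{1,3\}$. For every metric $\gamma$ of area one on a surface of genus $g$, as $N\to\infty$,*
$$\log Z_\beta(N\gamma)\sim\kappa_\beta N-\frac\chi{12}\log N+\frac12\log\det\Delta_\gamma+c_{\beta,g}+\sum_{k\ge1}N^{-k}\int I_k(\gamma)\,\sigma.\tag{0.2}$$
*The constant $\kappa_\beta$ depends only on $\beta$. Each $I_k$ is a local invariant of weight $2k+2$. The constant $c_{\beta,g}$ and the coefficients of $I_k$ depend only on $\beta$ and $g$. The expansion is uniform on $C^\infty$-compact sets of metrics.*

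The new case is $\beta=3$. The same proof covers $\beta=1$, which we need for the comparison with (0.1). On a flat torus all the $I_k$ vanish, so the remainder after the constant term is $O(N^{-\infty})$.

### 0.4 Ideas of the proof

We first transfer the planar gap inequality of [O1] to $X$. The gap implies that two wave functions which violate the Laughlin conditions in distant regions have almost orthogonal excited components. From this we prove screening, and show that local statistics are insensitive to distant changes of the geometry.

Screening controls variations at fixed $N$, but does not by itself compare different values of $N$. For that purpose we insert two particles, each with a neutralising amount of area, in two distant discs. We show that the two insertions are asymptotically independent. The second difference in $N$ of the non-geometric part of the free energy is then $O(N^{-\infty})$. This excludes oscillations and fractional powers of $N$.

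Finally, the force balance equation shows that the mean electric field is a local quantity. Linearising this fact determines the structure of the charge covariance. The only non-local part of the variation of $\log Z_\beta$ is then the variation of $\frac12\log\det\Delta$. The term $-\frac\chi{12}\log N$ is the scaling anomaly of this determinant.

### 0.5 Remarks on the assumptions

The value $\beta=3$ enters through Theorem 2.1, which we quote from the preprint [O1]. Its proof uses exact finite computations and has been formalised in Lean. We prove nothing for other non-determinantal values of $\beta$. For large $\beta$ the gas is expected to crystallise, so (0.2) should not hold for all $\beta$.

We take $E$ of rank one, which is the case in which $S_p^3$ is a Laughlin state. We do not evaluate $\kappa$ or $c_g$.

### 0.6 Comparison with related works

For $\beta=1$, expansions on closed surfaces are proved in [KMMW, SY, Bo], and the planar problem is treated in [P1].

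For general $\beta$ in the plane, the free energy is known through order $N$, with a power-saving error [LS, BBNY, AS]. Boursier and Leblé [BL] establish a fluid phase at high temperature. For $\Gamma=6$, the logarithmic term was tested numerically by Téllez and Forrester [TF]. The dependence on the metric was derived non-rigorously in [CLW, FK, BR]; see the survey [K]. We have found no proof of the logarithmic or constant term at $\Gamma=6$ in the literature.

Several of our tools have antecedents.

- Particle loss is used in [O2], and by Liu and Zhu [LZ] to transfer the gap to deformed bands.
- A gap on dilated surfaces is also reported in [P2]. We claim no priority for Theorem 2.2, and prove it because we need a uniform version.
- The passage from a gap to clustering and to local stability follows the ideas of [HK, HW].
- The weak form of Lemma 4.1 is due to Eum [Eu].
- The force balance equation is the Ward identity of [ZW, CLW].

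### 0.7 Organisation of the paper

Section 1 relates Laughlin states to the Coulomb gas. Section 2 proves the gap on $X$, and Section 3 derives screening. Section 4 compares different particle numbers and expands the correlation functions. Section 5 proves the two theorems.

Throughout, $\beta\in\{1,3\}$. *Negligible* means $O(N^{-k})$ for every $k$. If a function has polynomially bounded derivatives of every order, interpolation allows us to differentiate a negligible bound, or a complete expansion, for that function. We do so without further comment.

## 1. Preliminaries

This section fixes notation and recalls classical facts. We introduce the gas in Section 1.1, the Laughlin states in Section 1.2, and the one-particle estimates in Section 1.3.

### 1.1 The Coulomb gas

A *datum* is a pair $(\gamma,f)$, where $\gamma$ is a metric of area one on the oriented surface $X$ and $f$ is a smooth real function. The metric determines the complex structure. All estimates are uniform when the datum stays in a $C^\infty$-compact set. Put
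$$Y_N(\gamma,f)=\frac1{N!}\int\exp\Big(-\beta\sum_{i<j}G(z_i,z_j)+\sum_i\big(f-\tfrac\beta2R\big)(z_i)\Big)\sigma^{\otimes N},$$
so that
$$Z_\beta(N\gamma)=N^{(1-\beta/2)N}\,Y_N(\gamma,0).\tag{1.1}$$

Let $\mathbf P$ be the associated probability measure, $\mathbf E$ its expectation, and $\|\cdot\|_2$ the norm of $L^2(\mathbf P)$. Let $\rho_k$ and $\rho_k^T$ be its correlation functions and truncated correlation functions with respect to $\sigma$.

Suppose that $\gamma'$ is conformal to $\gamma$, with $\sigma'=\sigma+dd^c\varphi$. Then $G'=G+\varphi(x)+\varphi(y)-\int\varphi(\sigma+\sigma')$. Hence
$$Y_N(\gamma',f)=e^{\frac{\beta N^2}2\int\varphi(\sigma+\sigma')}\,Y_N\Big(\gamma,\ f-\beta N\varphi+\big(1-\tfrac\beta2\big)\log\frac{\sigma'}\sigma\Big),\tag{1.2}$$
and the two probability measures coincide.

### 1.2 Laughlin states

Let $N$ be large, and let $(M,h)$ be a Hermitian holomorphic line bundle of degree $N+g-1$. Let $S$ be the Slater determinant of a basis of $H^0(X,M)$. Define $A:X^N\to J$ by $A(z)=M(-\sum z_i)$. The divisor of $S$ is the sum of $A^*\Theta$ and the diagonals $\{z_i=z_j\}$ [Fa].

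**Lemma 1.1.** *Let $w$ solve $dd^cw=N\sigma-\frac12c_1(TX,\gamma)-c_1(M,h)$. For some constant $C>0$,*
$$|S|^2=C\,\|\vartheta(A)\|^2\exp\Big(-\sum_{i<j}G(z_i,z_j)+\sum_i\big(w-\tfrac12R\big)(z_i)\Big).$$

*Proof.* Let $\omega_B=\frac i2\sum\omega_k\wedge\bar\omega_k$, where the $\omega_k$ are an orthonormal basis of holomorphic forms for the norm $\frac i2\int\omega\wedge\bar\omega$. This is the pull-back of the Chern form of $\mathcal O(\Theta)$ by $A$ in one variable. Schiffer's formula for $\partial_x\bar\partial_yG$ [Fa] gives
$$dd^cR=2\sigma-c_1(TX,\gamma)-2\omega_B.$$
By the Poincaré–Lelong formula, the logarithm of the ratio of the two sides is harmonic in each variable. It is therefore constant. ∎

Given a datum and $M$, choose $h$ so that $\beta w=f$, and put $\mathcal L=M^\beta$. Let $\mathcal V$ be the space of antisymmetric holomorphic sections of $\mathcal L^{\boxtimes N}$ that vanish to order at least $\beta$ on the diagonals. Since $\mathrm{Sym}^NX\to J$ is a projective bundle, $\mathcal V$ consists of the sections
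$$\Psi_\theta=S^\beta\,\theta(A)/\vartheta(A)^\beta,\qquad\theta\in H^0(J,\mathcal O(\beta\Theta));$$
see also [KZ]. By Lemma 1.1,
$$|\Psi_\theta|^2\sigma^{\otimes N}=C\,\|\theta(A)\|^2\,\mathbf P,\tag{1.3}$$
with $C$ independent of $\theta$.

Twisting $M$ by $a\in\mathrm{Pic}^0(X)$ replaces $A$ by $A+a$ and leaves $\mathbf P$ unchanged. Averaging (1.3) over $a$ shows that *$\mathbf P$ is a mixture of the laws of normalised Laughlin states.*

### 1.3 Bergman kernels

Put $\mathcal H=H^0(X,\mathcal L)$ and $\mathcal P=H^0(X,\mathcal L^2\otimes K_X)$. Let $\Pi$ be the orthogonal projector onto $\mathcal H$.

*Magnetic units* refer to the metric $\pi\beta N\gamma$. In these units, let $\mathsf d$ be the distance and let $dx$ be $2/\pi$ times the area element. We norm $\mathcal P$ using $dx$, and $\mathcal H$ using $dx/2$.

The bundle $\mathcal L$ is a high power of a positive line bundle, twisted by a bundle from a bounded family. The following standard facts therefore hold uniformly, also in $M$ [MM1, Chapters 4 and 7], [MM2].

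**(B1)** In magnetic units, the Bergman kernels of $\mathcal H$ and $\mathcal P$ and their covariant derivatives are $O(e^{-c\mathsf d})$. In normal coordinates and frames they converge locally smoothly to $e^{\zeta\bar\zeta'}$ and $e^{2\zeta\bar\zeta'}$. Their derivatives along smooth families of data are polynomially bounded in $N$.

**(B2)** Let $s\in L^2(X,\mathcal L)$ be holomorphic on the ball of $\gamma$-radius $r\ge N^{-1/2}$ about $y$. Then $\Pi s-s$ and its first derivative at $y$ are bounded by $N^Ce^{-cr\sqrt N}\|s\|$.

**(B3)** If $u:X\to S^1$ is smooth, then $(\Pi u\Pi)^\dagger(\Pi u\Pi)=\Pi-\frac cN\Pi|du|^2\Pi+O(N^{-2})$, with $c>0$ independent of $u$.

To obtain (B2), take a cut-off $\eta$ supported in the ball and equal to one on the ball of radius $r/2$. Apply (B1) to $(1-\eta)s$. Apply the Agmon estimate to $\eta s-\Pi(\eta s)$, which is the minimal solution of $\bar\partial u=s\,\bar\partial\eta$.

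A fermionic annihilation operator has the same norm as its one-particle vector. So (B1) shows that the correlation functions of any unit vector of $\Lambda^N\mathcal H$ satisfy
$$\rho_1\le(\beta+o(1))N,\qquad\rho_k\le(CN)^k,\tag{1.4}$$
and have polynomially bounded derivatives. The same holds for the mixture $\mathbf P$.

## 2. The spectral gap on a Riemann surface

In this section $\beta=3$, and we use magnetic units. Section 2.1 states the planar inequality. Section 2.2 defines the Hamiltonian on $X$, and Section 2.3 proves that it has a gap.

### 2.1 The planar inequality

Let $c_0,c_1,\dots$ satisfy the canonical anticommutation relations. For $n=j+k\ge1$, put
$$v_{jk}=(k-j)\Big(\frac{1}{2^{n+1}n}\binom nj\Big)^{1/2},\qquad B_n=\sum_{j+k=n}v_{jk}c_jc_k,\qquad H_0=\sum_{n\ge1}B_n^\dagger B_n.$$
The operator $H_0$ is the sum, over pairs of particles, of the projectors onto relative angular momentum one. It preserves the particle number and the degree $\mathsf D=\sum jc_j^\dagger c_j$. Their joint eigenspaces are finite-dimensional, and we call them *sectors*.

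If $\psi(\zeta)=\sum c_j\zeta^j/\sqrt{j!}$, then
$$\psi(\zeta)\psi'(\zeta)=\sum_{n\ge1}B_n\frac{(\sqrt2\zeta)^{n-1}}{\sqrt{(n-1)!}}.\tag{2.1}$$

**Theorem 2.1** ([O1, Theorem 1.1 and its planar consequence]). *In every sector, $H_0^2\ge\frac1{25}H_0$.*

### 2.2 The Hamiltonian on $X$

Let $\psi(y)$ be the annihilation field on $\Lambda\mathcal H$, and put $B(y)=\psi(y)\nabla\psi(y)$. Since $\psi(y)^2=0$, this does not depend on the connection. It defines a map $b:\Lambda\mathcal H\to\mathcal P\otimes\Lambda\mathcal H$. Set
$$H=b^\dagger b=\int B(y)^\dagger B(y)\,dy.$$
By antisymmetry, the kernel of $H$ in $\Lambda^N\mathcal H$ is $\mathcal V$.

Let $\mathcal K$ be the integral operator with kernel $[B(y),B(y')^\dagger]$. By (B1) and the anticommutation relations,
$$\|\mathcal K(y,y')\|\le Ce^{-c\,\mathsf d(y,y')},\qquad bH=(H+\mathcal K)\,b.\tag{2.2}$$
In particular, $\mathcal K$ is uniformly bounded.

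At each $x\in X$ choose a normal coordinate and frame. Taylor expansion of $\psi$ and $B$, as in (2.1), defines operators $\hat c_j$ and $\hat B_n=\sum v_{jk}\hat c_j\hat c_k$. Let $t_{n,x}\in\mathcal P$ represent the $n$-th Taylor coefficient in the normalisation (2.1). For $\xi\in\mathcal P\otimes\Lambda\mathcal H$, write $\xi_n(x)=\langle t_{n,x},\xi\rangle$.

For fixed indices, (B1) gives $\{\hat c_j,\hat c_k^\dagger\}\to\delta_{jk}$ and $\langle t_{n,x},t_{n',x}\rangle\to\delta_{nn'}$. It also gives
$$\int\langle\xi_n(x),\xi'_n(x)\rangle\,dx=\langle\xi,\xi'\rangle+o(1)\|\xi\|\|\xi'\|.\tag{2.3}$$
Indeed, (2.3) is exact in the plane, where it is the resolution of the identity by magnetic translates. On $X$ the corresponding kernel decays exponentially and converges locally to the planar one, so Schur's test applies.

### 2.3 Transfer of the gap

**Theorem 2.2.** *For large $N$, the operator $H$ has no eigenvalue in $(0,\frac1{100})$.*

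*Proof. Step 1: a deformed planar model.* Fix a small $\delta>0$. Choose a smooth non-decreasing function $\lambda$ on $[0,\infty)$ which vanishes on $[0,1]$, is affine on $[2,\infty)$, and satisfies $\int_1^\infty e^{-4\lambda}\le\delta$. For a large integer $m$, put
$$\mu_j=\big(1-\tfrac1m\big)e^{-\lambda(j/m)},\qquad\alpha_n=\big(1-\tfrac1m\big)^2e^{-2\lambda(n/2m)},\qquad\tilde v_{jk}=\frac{\alpha_{j+k}}{\mu_j\mu_k}v_{jk}.$$
Define $\tilde B_n$ and $\tilde H$ using $\tilde v$ in place of $v$.

By Stirling's formula, $|v_{jk}|\le Cn^{-1/4}e^{-c(j-k)^2/n}$. Since $\lambda''$ is bounded and $\lambda$ differs from an affine function by a bounded one,
$$|\tilde v_{jk}-v_{jk}|\le C_\delta\,|v_{jk}|\,(j-k)^2/m^2.$$
This difference vanishes if $j,k\ge2m$, so the terms with $j+k>8m$ are exponentially small. Summing gives $\sum_k|v_{jk}|\le C(1+j)^{1/4}$ and
$$\sum_n\Big(\sum_{j+k=n}|\tilde v_{jk}-v_{jk}|\Big)^2=O(m^{-1/2}),\qquad\sum_{j,k,k'}|\tilde v_{jk}\tilde v_{jk'}-v_{jk}v_{jk'}|=O(m^{1/2}).\tag{2.4}$$

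Rescaling the $j$-th mode by $\mu_j$ maps $\ker H_0$ onto $\ker\tilde H$ in every sector. By (2.4), the column operators $(B_n)$ and $(\tilde B_n)$ differ by $O(m^{-1/4})$ in norm. Their singular values differ by at most this amount. Theorem 2.1 therefore gives $\tilde H^2\ge\tilde H/50$ for large $m$.

*Step 2: finitely many modes.* Let $n_1\ge 2m$ be a large integer. Consider $H_1=\sum_{n\le n_1}\tilde B_n^\dagger\tilde B_n$, acting on the modes $0,\dots,n_1$. We have
$$H_1^2\ge\frac1{50}\Big(1-\frac{\mathsf D}{n_1}\Big)H_1=\frac1{50}\sum_{n\le n_1}\tilde B_n^\dagger\Big(1-\frac{\mathsf D+n}{n_1}\Big)\tilde B_n.\tag{2.5}$$
In sectors with $\mathsf D\le n_1$, this holds because $H_1=\tilde H$. In the other sectors the right side is non-positive.

*Step 3: passage to $X$.* Fix $x\in X$. For large $N$, the one-particle map $\mathbf C^{n_1+1}\to\mathcal H$ underlying $c_j\mapsto\mu_j\hat c_j$ is a contraction. Dilate it to an isometry into $\mathcal H\oplus\mathbf C^{n_1+1}$, and take the vacuum expectation on the second summand. This gives a unital completely positive map $\mathcal T$. On normally ordered polynomials it acts by the substitution $c_j\mapsto\mu_j\hat c_j$.

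The substitution sends $\tilde B_n$ to $\alpha_n\hat B_n$. For large $N$ we also have
$$\mathcal T(\mathsf D)\le C_m:=2\sum_{j\ge0} j\mu_j^2,\qquad\sum_{n\le n_1}\alpha_n^2\hat B_n^\dagger\hat B_n\le H.$$

Let $H\Psi=\varepsilon\Psi$ with $0<\varepsilon\le1$. Normalise $\Psi$ so that $\xi=b\Psi$ has norm one. By (2.2),
$$\varepsilon=\langle\xi,H\xi\rangle+\langle\xi,\mathcal K\xi\rangle,$$
and both terms are bounded. Normally order (2.5), apply $\mathcal T$, and evaluate on $\Psi$. With all indices at most $n_1$, we obtain
$$\sum_n\alpha_n^2\langle\xi_n,H\xi_n\rangle+\sum_{n,n'}\alpha_n\alpha_{n'}\big\langle\xi_n,\mathcal T[\tilde B_n,\tilde B_{n'}^\dagger]\,\xi_{n'}\big\rangle\ge\frac1{50}\sum_n\alpha_n^2\Big(1-\frac{C_m+n}{n_1}\Big)\|\xi_n\|^2.\tag{2.6}$$

*Step 4: averaging.* Put $n_0=\lfloor2(1-\delta)m\rfloor$. Integrate (2.6) over $x$ and divide by $n_0$. We let $N\to\infty$, then $n_1\to\infty$, then $m\to\infty$.

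We have $\alpha_n=(1-1/m)^2$ for $n\le n_0$, and $\sum_{n>n_0}\alpha_n^2\le5\delta m$. By (2.3), the first term becomes $\langle\xi,H\xi\rangle+O(\delta)$, and the right side becomes $\frac1{50}+O(\delta)$.

We claim that the second term becomes $\langle\xi,\mathcal K\xi\rangle+O(\sqrt\delta)$. With $k=n-j$ and $k'=n'-j$,
$$[\tilde B_n,\tilde B_{n'}^\dagger]=\sum_j\tilde v_{jk}\tilde v_{jk'}\,(2\delta_{kk'}-4c_{k'}^\dagger c_k).\tag{2.7}$$
By (2.3), we may alter the entries of the matrix in the second term by operators whose norms sum to $o(m)$. We make four reductions.

1. By (2.4) and (2.7), we may replace $\tilde B$ by $B$.

2. The matrix $([B_n,B_{n'}^\dagger])$ is a compression of the planar operator $\mathcal K$, so its norm is bounded by an absolute constant. The map $\mathcal T$ is completely contractive. By Cauchy–Schwarz, discarding the rows $n>n_0$ costs $O(\sqrt\delta)$.

3. For $n\le n_0$, the terms of (2.7) with $\max(j,k,k')>m$ have exponentially small sum. In the other terms, the factors $\alpha$ and $\mu$ equal $1+O(1/m)$. Removing these factors changes the entries by $O(m^{1/2})$ in total. As $N\to\infty$, the remaining entries can be replaced by $[\hat B_n,\hat B_{n'}^\dagger]$.

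4. Put $\Pi_x=\sum_{n'\le n_1}|t_{n',x}\rangle\langle t_{n',x}|$. Then $\sum_{n'}[\hat B_n,\hat B_{n'}^\dagger]\xi_{n'}=(\mathcal K\Pi_x\xi)_n(x)$. Apply Schur's test to the map $\xi\mapsto(\mathcal K(1-\Pi_x)\xi)_n(x)$, with values in $L^2(dx)\otimes\Lambda\mathcal H$. By (B1) and (2.2), the upper limit of its norm as $N\to\infty$ is at most
$$C_n\sum_{n'>n_1}\|e^{-c|\zeta|}t_{n'}\|_{L^1}\,\|t_{n'}\|_{L^1}.$$
Here the $t_{n'}$ are the planar monomials in (2.1), with their Gaussian weight. The summand is $O(e^{-c'\sqrt{n'}})$. So we may replace $\Pi_x$ by $1$ as $n_1\to\infty$.

What remains is $n_0^{-1}\sum_{n\le n_0}\int\langle\xi_n,(\mathcal K\xi)_n\rangle\,dx$, and (2.3) proves the claim.

Thus $\varepsilon\ge\frac1{50}-C\sqrt\delta$ for large $N$, with $C$ independent of $\delta$ and $\Psi$. Taking $\delta$ small gives the theorem. ∎

## 3. Screening

We now turn the gap into statements about $\mathbf P$. Section 3.1 gives the basic decay estimate. Section 3.2 shows that the law of $A$ cannot concentrate. Section 3.3 combines the two. Distances are again measured with $\gamma$.

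### 3.1 Distant defects

For an open set $U\subset X$, let $\mathcal O_U\subset L^2(X,\mathcal L)$ be the closed subspace of sections holomorphic on $U$. We call $\Phi\in\Lambda^NL^2(X,\mathcal L)$ *admissible on $U$* if $\Phi\in\Lambda^N\mathcal O_U$ and $\Phi$ vanishes to order at least $\beta$ along $z_1=z_2\in U$. The admissible vectors form a closed subspace.

We call a bounded symmetric function $W$ on $X^N$ *holomorphic on $U$* if it is holomorphic in each variable lying in $U$. In that case $W\Psi$ is admissible on $U$ for every $\Psi\in\mathcal V$.

Let $P$ be the orthogonal projector onto $\mathcal V$, and let $T_W=PWP|_{\mathcal V}$.

**Proposition 3.1.** *Let $\Phi,\Phi'$ be admissible on $U,U'$ respectively. If $X\setminus U$ and $X\setminus U'$ are at distance at least $r$, then*
$$|\langle\Phi',(1-P)\Phi\rangle|\le N^Ce^{-cr\sqrt N}\|\Phi\|\|\Phi'\|.$$

*Proof.* We may assume that $r\ge3N^{-1/2}$ and that both vectors have norm one. Call a quantity *small* if it obeys a bound of the stated form. Let $\Omega,\Omega'$ be the $r/3$-neighbourhoods of the two complements. Put $\mathbf\Pi=\Pi^{\otimes N}$.

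By (B2), $(1-\Pi_i)\Phi$ is small where $z_i\notin\Omega$, and $(1-\Pi_i)\Phi'$ is small where $z_i\notin\Omega'$. Since
$$1-\mathbf\Pi=\sum_i(1-\Pi_i)\,\Pi_1\cdots\Pi_{i-1}\,(1-\Pi_i),$$
the pairing $\langle\Phi',(1-\mathbf\Pi)\Phi\rangle$ is small. This settles the case $\beta=1$, where $P=\mathbf\Pi$.

Let $\beta=3$, and put $\xi=b\mathbf\Pi\Phi$ and $\xi'=b\mathbf\Pi\Phi'$. Apply (B2) in the first two variables and use the vanishing on the diagonal. It follows that $\xi$ is small outside $\Omega$, and that $\xi'$ is small outside $\Omega'$. Also $\|b\|\le N^C$. By (2.2) and Theorem 2.2,
$$\langle\mathbf\Pi\Phi',(1-P)\mathbf\Pi\Phi\rangle=\int_0^T\langle\xi',e^{-t(H+\mathcal K)}\xi\rangle\,dt+O(e^{-T/100}).$$

Regard $H+\mathcal K$ as acting on all $L^2$ sections of $\mathcal L^2\otimes K_X$ with values in $\Lambda\mathcal H$. Conjugate it by $e^{c\,\mathsf d(\cdot,\Omega)}$, with $c$ small. The non-negative operator $H$ is unchanged, and $\mathcal K$ stays bounded by (2.2). Hence
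$$\|1_{\Omega'}e^{-t(H+\mathcal K)}1_\Omega\|\le e^{Ct-c'r\sqrt N},\qquad\|e^{-t(H+\mathcal K)}\|\le e^{Ct}.$$
Take $T$ to be a sufficiently small multiple of $r\sqrt N$. ∎

### 3.2 The law of the Abel sum

After choosing an origin, identify $J$ with a fixed real torus. Denote its characters by $e_n$, $n\in\mathbf Z^{2g}$.

**Lemma 3.2.** *Every weak limit of the law of $A$ under $\mathbf P$, as $N\to\infty$, is absolutely continuous. For large $N$ we have $\mathbf E\|\theta(A)\|^2\ge c\sup\|\theta\|^2$, and consequently $\|W\Psi\|\le C\|W\|_2\|\Psi\|$ for $\Psi\in\mathcal V$.*

*Proof.* Up to a constant phase, $e_n(A)=\prod u(z_i)$ for a harmonic map $u:X\to S^1$. Its expectation in a unit vector of $\Lambda^N\mathcal H$ is bounded by the product of the $N$ largest singular values of $\Pi u\Pi$.

The sum of the $N$ smallest eigenvalues of $\Pi|du|^2\Pi$ has the form $\int|du|^2\varrho\,\sigma$, where $\int\varrho\,\sigma=N$ and $0\le\varrho\le(\beta+o(1))N$. A non-zero harmonic form has finitely many zeros. By compactness, this sum is at least $c|n|^2N$. By (B3),
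$$\limsup_{N\to\infty}|\mathbf E\,e_n(A)|\le e^{-c|n|^2}.$$
This gives absolute continuity. The other assertions follow by compactness and (1.3). ∎

### 3.3 Locality

Put $r_N=N^{-2/5}$. Let $\Omega$ be a union of boundedly many closed balls of radius $O(r_N)$. A *local observable* on $\Omega$ is a symmetric function $F$, with $|F|\le N^C$, that depends only on the particles in $\Omega$. Fix $\epsilon>0$, and let $U$ be the open $\epsilon r_N$-neighbourhood of $\Omega$.

**Theorem 3.3.** *Let $F$ be a local observable on $\Omega$.*

1. *For every $M$, the operator $T_F-\mathbf EF$ is negligible.*
2. *If $W$ is holomorphic on $U$ and $|W|\le N^C$, then $\mathbf E(FW)-\mathbf EF\,\mathbf EW$ is negligible.*
3. *Changing the datum outside a fixed closed disc containing $U$ changes $\mathbf EF$ by a negligible amount.*

*Proof. Step 1: $T_F$ is almost scalar.* It suffices to argue along subsequences on which the data and the law of $A$ converge. Let $\nu$ be the limiting law. Under (1.3), the operators $T_{e_n(A)}$ converge to the Toeplitz operators of the functions $e_n$ on $H^0(J,\mathcal O(\beta\Theta))\subset L^2(\nu)$.

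These limits have scalar commutant. Otherwise they would have a non-trivial reducing subspace. There would then be non-zero $\theta,\theta'$ with $\int e_n\langle\theta,\theta'\rangle\,d\nu=0$ for all $n$. This is impossible because $\nu$ is absolutely continuous.

The dimension is finite, so finitely many characters already have scalar commutant. For these characters and large $N$,
$$\|T^\circ\|\le C\max_n\|[T,T_{e_n(A)}]\|\qquad\text{for all }T\in\mathrm{End}\,\mathcal V,\tag{3.1}$$
where $T^\circ$ is the traceless part of $T$.

In the product $e_n(A)=\mathrm{const}\cdot\prod u(z_i)$, replace $u$ on each component of $U$ by one of its values there. Call the result $W_n$. Both $W_n$ and $\overline W_n$ are holomorphic on $U$, while $F$ and $\bar F$ are holomorphic on $X\setminus\Omega$. By Proposition 3.1, $[T_F,T_{W_n}]$ is negligible.

Moreover, $|W_n-e_n(A)|\le Cr_N\#\{i:z_i\in U\}$. By (1.4),
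$$\|T_{W_n}-T_{e_n(A)}\|=O(Nr_N^3)=O(N^{-1/5}).$$
So (3.1) gives $\|T_F^\circ\|\le CN^{-1/5}\|T_F^\circ\|+O(N^{-\infty})$. Hence $T_F=c(F)+O(N^{-\infty})$ for a scalar $c(F)$.

*Step 2: invariance of $c(F)$.* We consider smooth paths of two kinds. In the first, the datum is fixed and $M$ is twisted by flat bundles. In the second, the datum varies outside a disc containing $U$, and $M$ follows it smoothly.

In both cases the Hermitian bundles with connection can be identified over $U$. For the first kind, this holds because each component of $U$ lies in a disc. Multiplying also by the square root of the ratio of the area forms, we identify the $L^2$ spaces unitarily. The subspace of vectors admissible on $U$ is then independent of the parameter $t$.

The projector $P_t$ is the kernel projector of $H+\sum_i(1-\Pi_i)$ on $\Lambda^NL^2$, where $H$ is omitted if $\beta=1$. This operator has gap at least $1/100$. Its derivative is polynomially bounded by (B1). Parallel transport therefore gives unit vectors $\Psi_t\in\mathcal V_t$ with $P_t\dot\Psi_t=0$ and $\|\dot\Psi_t\|\le N^C$.

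The vector $\dot\Psi_t$ is admissible on $U$. By Proposition 3.1,
$$\frac d{dt}\langle\Psi_t,F\Psi_t\rangle=\langle\dot\Psi_t,(1-P_t)F\Psi_t\rangle+\langle\bar F\Psi_t,(1-P_t)\dot\Psi_t\rangle$$
is negligible. Thus $c(F)$ is constant along the path, up to a negligible error.

*Step 3: conclusion.* By paths of the first kind, $c(F)$ does not depend on $M$. Since $\mathbf P$ is a mixture of Laughlin laws, (1) follows.

By Proposition 3.1 and (1), $\langle\Psi,FW\Psi\rangle=\mathbf EF\,\langle\Psi,W\Psi\rangle+O(N^{-\infty})$ for unit $\Psi\in\mathcal V$. Averaging gives (2).

Two data that agree on a disc can be joined by linear interpolation, with the area corrected outside the disc. This gives (3). ∎

**Corollary 3.4.** *The following hold up to negligible errors.*

- (a) *Every normalised Laughlin state has the same correlation functions as $\mathbf P$.*
- (b) *$\rho_k^T(x_1,\dots,x_k)=0$ when the set of points has diameter at least $r_N$.*
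- (c) *$\rho_k(x_1,\dots,x_k)$ is unchanged if we add to $f$ a function $u$ that is harmonic on a fixed neighbourhood of the points. For $k=1$, such a function satisfies*
$$\int u(y)\rho_2^T(x,y)\,\sigma(y)=-u(x)\rho_1(x).\tag{3.2}$$
- (d) *Suppose that an orientation-preserving isometry between two discs, in surfaces of the same genus, identifies two data. Then it identifies their correlation functions on compact subsets of the discs.*

*Proof.* The correlation functions have polynomially bounded derivatives. Testing them against bumps of width $N^{-j}$, with $j$ arbitrary, reduces each statement to one about local observables.

Statement (a) is then part (1) of the theorem. For (b), split the points into two groups at distance at least $r_N/k$ and apply (2). For (c), differentiate along $f+tu$. The function $\sum u(z_i)$ is the real part of a function holomorphic on $U$, so (2) applies. For (d), the disc theorem extends the isometry, on a slightly smaller disc, to a diffeomorphism of the surfaces. Now apply (3). ∎

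## 4. Local expansions

We now obtain complete expansions of the correlation functions. Section 4.1 introduces the force balance equation. Section 4.2 compares different particle numbers. Section 4.3 expands the correlation functions, and Section 4.4 treats the mean potential.

Call a disc *flat* if $\gamma$ is Euclidean and $f$ is constant on it. By Corollary 3.4(d), $\rho_1$ has a common value inside all flat discs, up to a negligible error. Some datum has a flat disc of area greater than $9/10$. By (1.4) and $\int\rho_1\sigma=N$, the common value is at least $N/2$.

### 4.1 Force balance

Differentiating the integral that defines $\rho_1$ gives
$$d\rho_1(x)=\rho_1(x)\,d\big(f-\tfrac\beta2R\big)(x)-\beta\int d_xG(x,y)\,\rho_2(x,y)\,\sigma(y).\tag{4.1}$$

**Lemma 4.1.** *For $\theta\in H^0(J,\mathcal O(\beta\Theta))$, we have $\mathbf E\|\theta(A)\|^2=(1+O(N^{-\infty}))\int_J\|\theta\|^2$.*

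*Proof.* Normalise $\theta$ and put $q(a)=\mathbf E\|\theta(A+a)\|^2$. This is bounded below by Lemma 3.2. Let $\rho_k^a$ be the correlation functions of $q(a)^{-1}\|\theta(A+a)\|^2\,\mathbf P$.

They satisfy (4.1) with the additional term $q^{-1}\partial_a(q\rho_1^a)\circ d_xA$. Here $d_xA$ is the differential of $A$ in one variable. By Corollary 3.4(a), this additional term is negligible, and so is $\partial_a\rho_1^a$. Hence $\rho_1(x)\,(\partial_a\log q)\circ d_xA$ is negligible.

By (1.4), $\rho_1\ge N/2$ on a set of area at least $1/7$. The one-form $(\partial_a\log q)\circ d_xA$ is harmonic, so its size on such a set controls $\partial_a\log q$. Thus $q$ is constant up to a negligible error. Its mean is $\int_J\|\theta\|^2$. ∎

### 4.2 Adding particles

Take $f=0$. Fix a metric $\gamma$ with three disjoint closed flat round discs $\mathbb D_0,\mathbb D_1,\mathbb D_2$. For $j=1,2$, let $\nu_j$ be a smooth non-negative radial two-form of integral one. We take it to be supported in the interior of $\mathbb D_j$, away from the centre $x_j$.

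Let $\gamma_{kl}$ be the conformal metric with area form $N\sigma+k\nu_1+l\nu_2$, and put $Z_{kl}=Z_\beta(\gamma_{kl})$. Write $\rho^{kl}$ for the correlation functions of this gas of $N+k+l$ particles, taken with respect to that area form. For bounded $k,l$, the metrics normalised to area one stay in a compact set.

**Proposition 4.2.** *Inside $\mathbb D_0$, the functions $\rho_k^{10}$ and $\rho_k^{00}$ differ by a negligible amount. Moreover,*
$$Z_{11}Z_{00}=Z_{10}Z_{01}\,\big(1+O(N^{-\infty})\big).\tag{4.2}$$

*Proof. Step 1: insertion as an observable.* By Newton's theorem, there is a function $u_j$ supported in $\mathbb D_j$ with $dd^cu_j=\nu_j-\delta_{x_j}$.

The exponent in $Z_\beta$ is $-\beta/2$ times the renormalised energy of a neutral charge, namely the particles minus the area form. Adding $\delta_{x_j}-\nu_j$ to this charge multiplies the integrand by
$$W_j=C_j\prod_{i=1}^Ne^{-\beta u_j(z_i)}\Big(1+\frac{\nu_j}{N\sigma}(z_i)\Big)^{1-\beta/2},\qquad\log C_j=\beta N\int u_j\sigma+O(\log N).$$
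The two added charges do not interact. Hence, with $\mathbf E$ referring to $\gamma_{00}$,
$$\mathbf EW_1=\rho_1^{10}(x_1)\frac{Z_{10}}{Z_{00}},\qquad\mathbf EW_2=\rho_1^{01}(x_2)\frac{Z_{01}}{Z_{00}},\qquad\mathbf E(W_1W_2)=\rho_2^{11}(x_1,x_2)\frac{Z_{11}}{Z_{00}}.\tag{4.3}$$
The three correlation functions are bounded below, by flatness near $x_j$ and Corollary 3.4(b).

*Step 2: second moments.* Up to a polynomial factor, $W_1^2$ describes the insertion of two particles at $x_1$, after division by their distance to the power $2\beta$. The derivatives of $\rho_2^{20}$ are polynomially bounded. So $\mathbf EW_1^2\le N^CZ_{20}/Z_{00}$, and likewise $\mathbf EW_2^2\le N^CZ_{02}/Z_{00}$.

Let $dd^cu=\nu_1-\nu_2$, and put $\ell(t)=\log\mathbf E_{\gamma_{11}}\exp(-\beta t\sum u(z_i))$. By (1.2),
$$\log\frac{Z_{20}Z_{02}}{Z_{11}^2}=\ell(1)+\ell(-1)+O(1).$$
For $|t|\le1$, apply Corollary 3.4(b) to the datum with $f=-\beta tu$. It gives
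$$\ell''(t)=-\frac{\beta^2}2\iint(u(x)-u(y))^2\rho_2^T\,\sigma^{\otimes2}=O(N^2r_N^4)=O(N^{2/5}).$$
Since $\ell(0)=0$, we conclude from (4.3) that
$$\|W_1\|_2\|W_2\|_2\le e^{CN^{2/5}}\,\mathbf E(W_1W_2).\tag{4.4}$$

*Step 3: factorisation.* The measure $W_1\mathbf P/\mathbf EW_1$ is the gas of $\gamma_{10}$, conditioned to have a particle at $x_1$. Its expectation of $\|\theta(A)\|^2$ equals the unconditioned expectation for the bundle $M(x_1)$, multiplied by a ratio of densities at $x_1$. That ratio compares a Laughlin state with the gas. By Lemma 4.1 and Corollary 3.4(a), the result is $(1+O(N^{-\infty}))\int_J\|\theta\|^2$.

The same holds for $W_2$. Using (1.3) and Lemma 4.1 once more, we get
$$T_{W_j}=\mathbf EW_j\,\big(1+O(N^{-\infty})\big).$$

The function $W_j$ depends only on the particles in $\mathbb D_j$. Apply Proposition 3.1 and Lemma 3.2, and average over Laughlin states:
$$\mathbf E(W_1W_2)=\mathbf EW_1\,\mathbf EW_2\,\big(1+O(N^{-\infty})\big)+O\big(e^{-c\sqrt N}\|W_1\|_2\|W_2\|_2\big).$$
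By (4.4), the last term can be absorbed into the left side. Hence
$$\mathbf E(W_1W_2)=\mathbf EW_1\,\mathbf EW_2\,\big(1+O(N^{-\infty})\big).\tag{4.5}$$

Since $\|W_2\|_2\ge\mathbf EW_2$, (4.4) now gives $\|W_1\|_2\le e^{CN^{2/5}}\mathbf EW_1$. Let $F$ be a local observable in $\mathbb D_0$. The same argument, with $F$ in place of $W_2$, yields
$$\mathbf E(FW_1)/\mathbf EW_1=\mathbf EF+O(N^{-\infty}).$$
By Corollary 3.4(b), conditioning on a particle at $x_1$ has negligible effect on the correlation functions in $\mathbb D_0$. This proves the first assertion.

Apply that assertion with $N+1$ in place of $N$, together with Corollary 3.4(b) and (d). We find that $\rho_2^{11}(x_1,x_2)-\rho_1^{10}(x_1)\rho_1^{01}(x_2)$ is negligible. Now (4.3) and (4.5) give (4.2). ∎

**Corollary 4.3.** *There are functions $h_k$ on $\mathbf C^k$, depending only on $\beta$ and $g$, such that inside every flat disc*
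$$\rho_k^T(z_1,\dots,z_k)=N^kh_k(\sqrt Nz_1,\dots,\sqrt Nz_k)+O(N^{-\infty}).$$
*They are invariant under translations and rotations, and decrease faster than any power of the diameter of their argument.*

*Proof.* Let $h_k^N$ be the rescaled truncated function, defined for diameters at most $c\sqrt N$. By Corollary 3.4(d), it is invariant and independent of the datum, up to negligible errors. By Proposition 4.2, $h_k^{N+1}-h_k^N$ is negligible. Summing over $N$ gives the limit and the rate.

To prove decay at a large diameter $s$, apply Corollary 3.4(b) with $N=\lceil s^5\rceil$. ∎

### 4.3 Curved geometry

Near $x\in X$, choose a holomorphic coordinate $z$ centred at $x$ in which $\sigma=dd^c(\pi|z|^2+\varphi)$. We can arrange that, to any prescribed order, the Taylor series of $\varphi$ contains only monomials $z^a\bar z^b$ with $a,b\ge2$. To that order, the coordinate is unique up to rotation.

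The coefficient of $z^a\bar z^b$ in $\varphi$ is a component of a local invariant of weight $a+b-2$. The corresponding coefficient of $f$ has weight $a+b$.

**Proposition 4.4.** *Uniformly in $x$, and for $u/\sqrt N$ in a fixed small disc,*
$$\rho_1(x)\sim N\sum_{j\ge0}N^{-j/2}p_j,\qquad\rho_2^T\big(x,z=u/\sqrt N\big)\sim N^2\sum_{j\ge0}N^{-j/2}q_j(u).$$
*Here $p_j$ and $q_j(u)$ are polynomials of weight $j$ in the above Taylor coefficients. Their coefficients depend only on $\beta$ and $g$, and those of $q_j$ decrease rapidly in $u$. Also $p_0=1$, and $p_j=0$ for odd $j$.*

*Proof.* We may assume that $f(x)=0$. Cut off $\varphi$ in a small disc so that $\sigma_0=\sigma-dd^c\varphi$ is positive. The corresponding datum $(\gamma_0,0)$ is flat near $x$. By (1.2), $\mathbf P$ is obtained from its gas by tilting with $\exp\sum\mathsf v(z_i)$, where
$$\mathsf v=f-\beta N\varphi+\big(1-\tfrac\beta2\big)\log(\sigma/\sigma_0).$$
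Again by (1.2), the tilts by $t\mathsf v$, $0\le t\le1$, correspond to a compact family of data. Along this family,
$$\partial_t\rho_k^T(x_1,\dots,x_k)=\sum_i\mathsf v(x_i)\,\rho_k^T+\int\mathsf v(y)\,\rho_{k+1}^T(x_1,\dots,x_k,y)\,\sigma(y).$$

Take $x_1=x$. By Corollary 3.4(b), only points within distance $r_N$ of $x$ matter. There $|\mathsf v|\le C(r_N+Nr_N^4)\le Cr_N$. By (1.4),
$$\partial_t^j\rho_k^T=O\big(N^k(Nr_N^3)^j\big)=O(N^{k-j/5}).$$

Taylor's formula at $t=0$ therefore approximates $\rho_k^T$ to any desired order. In each of its terms, insert Corollary 4.3 and a sufficiently long Taylor polynomial of $\mathsf v$. The rapid decay of the $h_k$ lets us extend the integrals to the whole plane. After rescaling, each coefficient of weight $j$ carries the factor $N^{-j/2}$. This gives the expansions.

Rotation invariance makes $p_j$ vanish for odd $j$. The identity $\int\rho_1\sigma=N$ gives $p_0=1$. ∎

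### 4.4 The mean potential

Put $V(x)=\int G(x,y)\rho_1(y)\sigma(y)$, so that $\rho_1=N+\Delta V$.

**Proposition 4.5.** *There are scalar local invariants $Q_k(\gamma,\Delta f)$ of weight $2k$ such that, modulo constants,*
$$\beta V\sim f+\sum_{k\ge1}N^{-k}Q_k(\gamma,\Delta f).$$

*Proof.* Write $\gamma=e^\phi|dz|^2$ in a chart. The function $y\mapsto\partial_x\big(G(x,y)+\log|x-y|^2\big)$ is harmonic near $x$. Its value at $x$ is $\frac12\partial(R-\phi)$.

Insert $\rho_2=\rho_1\otimes\rho_1+\rho_2^T$ in (4.1), and apply (3.2) to this function. The terms involving $R$ cancel, leaving
$$\partial(\beta V-f)(x)=-\partial\log\rho_1-\frac\beta2\partial\phi+\frac\beta{\rho_1}\int\frac{\rho_2^T(x,y)}{x-y}\,\sigma(y)+O(N^{-\infty}).$$
By Proposition 4.4 and rotation invariance,
$$d(\beta V-f)\sim\sum_{k\ge0}N^{-k}\varpi_k,$$
where $\varpi_k$ is a local invariant one-form of weight $2k+1$.

By Corollary 3.4(c), $p_j$ and $q_j$ do not depend on the harmonic part of the Taylor series of $f$. So $\varpi_k$ depends on $f$ only through $F=\Delta f$, which has weight two. In particular, $\varpi_0=0$. Every germ $(\gamma,F)$ comes from some datum, so $\varpi_k$ is closed for every germ.

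It remains to find a local primitive. The linearisation of $(\gamma,F)\mapsto\varpi_k$ is a differential operator $\mathcal D$ with $d\circ\mathcal D=0$. Its top symbol satisfies $\xi\wedge\mathrm{symb}(\mathcal D)=0$, so it equals $\xi$ times a polynomial symbol. Induction on the order gives $\mathcal D=d\circ\mathcal E$ for a differential operator $\mathcal E$.

The coefficients of $\mathcal E$ are linear in derivatives of those of $\mathcal D$. The operator $\mathcal E$ is unique, hence natural. Under $(\gamma,F)\mapsto(s\gamma,F/s)$, the form $\varpi_k$ is multiplied by $s^{-k}$. So $Q_k=-k^{-1}\mathcal E(\gamma,-F)$ satisfies $dQ_k=\varpi_k$. ∎

**Corollary 4.6.** *The function $\log\big(Y_N(\gamma,f)/Y_N(\gamma,0)\big)$ has a complete expansion in integer powers of $N$, beginning with*
$$N\int f\sigma+\frac1{2\beta}\int f\Delta f\,\sigma+O(N^{-1}).\tag{4.6}$$
*For the datum $(\gamma,0)$, there are natural differential operators $\mathcal D_k$ such that*
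$$\mathrm{Cov}\Big(\sum u(z_i),\sum u'(z_i)\Big)\sim\frac1\beta\int u\Delta u'\,\sigma+\sum_{k\ge1}N^{-k}\int\Delta u\cdot\mathcal D_k\Delta u'\,\sigma.\tag{4.7}$$

*Proof.* Use $\rho_1=N+\Delta V$ and Proposition 4.5. For (4.6), integrate $\int f\rho_1\sigma$ along the data $(\gamma,tf)$. For (4.7), differentiate $\int u\rho_1\sigma$ along the data $(\gamma,tu')$. ∎

## 5. Proofs of the main results

Section 5.1 computes the variation of the free energy under an arbitrary change of metric, including changes of the complex structure. Section 5.2 integrates this formula and proves Theorem 0.2. Section 5.3 deduces Theorem 0.1.

### 5.1 The variation formula

Put $\mathcal F_N(\gamma)=\log Y_N(\gamma,0)-\frac12\log\det\Delta_\gamma$. A dot denotes the derivative along a path of metrics of area one.

**Proposition 5.1.** *There are local invariant symmetric two-tensors $\mathsf t_k$ of weight $2k$ such that*
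$$\dot{\mathcal F}_N\sim\sum_{k\ge0}N^{1-k}\int\langle\mathsf t_k(\gamma),\dot\gamma\rangle\,\sigma.$$

*Proof.* Call a quantity *local* if it has an expansion of this form. Terms containing derivatives of $\dot\gamma$ are brought to this form by integration by parts.

Let $\eta$ be a fixed cut-off on $X\times X$, supported near the diagonal and equal to one on a smaller neighbourhood of it. By the Hadamard parametrix, $G_0=G+\eta\log d^2$ is smooth, and it depends smoothly on the metric. Its restriction to the diagonal is $R$.

Let $\mathcal C$ be the covariance measure, that is, $\rho_2^T\sigma^{\otimes2}$ plus the measure $\rho_1\sigma$ on the diagonal. Differentiating the definition of $Y_N$ gives
$$(\log Y_N)^{\textstyle\cdot}=\int\rho_1\dot\sigma-\frac\beta2\iint\dot G\,(\rho_1\sigma)^{\otimes2}+\frac\beta2\iint\eta\,\frac{(d^2)^{\textstyle\cdot}}{d^2}\,\rho_2^T\,\sigma^{\otimes2}-\frac\beta2\iint\dot G_0\,d\mathcal C.\tag{5.1}$$

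*The first and third terms* are local by Proposition 4.4. For the third, expand $(d^2)^{\textstyle\cdot}/d^2$ about $x$ in functions homogeneous of degree $j\ge0$. Their coefficients have weight $j$. The contributions of odd total weight vanish by rotation invariance.

*The second term.* Hold the measure $\rho_1\sigma$ fixed. Its Green energy for $\gamma_t$ is
$$\max_u\Big(2\int u\,(\rho_1\sigma-N\sigma_t)-\int u\,\Delta_tu\,\sigma_t\Big),$$
and at the initial time the maximum is attained at $u=V$. The derivative of the energy is therefore $-2N\int V\dot\sigma$, minus the variation of the Dirichlet form at $V$. This is local by Proposition 4.5, since $\int\dot\sigma=0$.

*The fourth term.* Expand the smooth kernel $\dot G_0$ as a rapidly convergent sum of products, and apply (4.7). This gives
$$\iint\dot G_0\,d\mathcal C\sim\frac1\beta\int(\Delta_x\dot G_0)|_{y=x}\,\sigma+\sum_{k\ge1}N^{-k}\int(\mathcal D_{k,y}\Delta_x\Delta_y\dot G_0)|_{y=x}\,\sigma.\tag{5.2}$$

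Off the diagonal, $\Delta_xG=\Delta_yG=-1$. Hence $\Delta_y\Delta_x\dot G=-\dot\Delta_x\Delta_yG=0$ there. Near the diagonal, $\Delta_x\Delta_y\dot G_0$ is thus the smooth extension of $\Delta_x\Delta_y\big((d^2)^{\textstyle\cdot}/d^2\big)$. So the series over $k\ge1$ in (5.2) is local.

Differentiating the identity $\Delta_xG_0=-1+\Delta_x\log d^2$, valid near the diagonal, gives
$$\int(\Delta_x\dot G_0)|_{y=x}\,\sigma=-\int(\dot\Delta_xG_0)|_{y=x}\,\sigma+\text{local}.$$

On the other hand, $(\log\det\Delta)^{\textstyle\cdot}$ is the finite part of $\mathrm{Tr}(\dot\Delta\,Ge^{-s\Delta})$ as $s\to0$. The kernel $G_0$ contributes $\int(\dot\Delta_xG_0)|_{y=x}\,\sigma$. By the heat kernel expansion, $\eta\log d^2$ contributes a local term of weight two.

The fourth term of (5.1) is therefore $\frac12(\log\det\Delta)^{\textstyle\cdot}$ plus a local quantity. ∎

### 5.2 Proof of Theorem 0.2

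*Step 1: dependence on the metric.* Let $\mathsf a_k$ be the one-form $\dot\gamma\mapsto\int\langle\mathsf t_k,\dot\gamma\rangle\sigma$ on the space of all metrics. Integrating Proposition 5.1 around loops shows that $\mathsf a_k$ is closed on the metrics of area one.

We claim that it is closed on all metrics. The quantity $d\mathsf a_k(\dot\gamma_1,\dot\gamma_2)$ is the integral of a bidifferential expression. By a partition of unity, it suffices to consider two variations supported in one small disc. Make them area-preserving by adding variations supported in two further disjoint discs. This does not change $d\mathsf a_k$, which must therefore vanish. Homogeneity extends the conclusion to every area.

The form $\mathsf a_k$ is homogeneous of degree $1-k$. For $k\ge2$, Cartan's formula gives
$$\mathsf a_k=d\int I_{k-1}\,\sigma,\qquad I_{k-1}=\frac{\mathrm{tr}\,\mathsf t_k}{1-k}.$$

The tensor $\mathsf t_0$ is a multiple of $\gamma$, so it contributes nothing at fixed area. The tensor $\mathsf t_1$ is a constant times the Gauss curvature times $\gamma$. Since $\mathcal F_N$ is invariant under diffeomorphisms, $\mathsf t_1$ is divergence-free for every metric. Hence $\mathsf t_1=0$.

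The zeta function of $\Delta$ equals $\chi/6-1$ at zero, so
$$\det\Delta_{s\gamma}=s^{1-\chi/6}\det\Delta_\gamma.\tag{5.3}$$
The space of metrics of area one is connected. Thus, for each $j\ge2$, there are numbers $C_N$, independent of $\gamma$, such that
$$\log Z_\beta(N\gamma)=C_N+\frac12\log\frac{\det\Delta_{N\gamma}}N+\sum_{k=1}^j\int I_k(N\gamma)\,N\sigma+O(N^{-j-1}).\tag{5.4}$$

*Step 2: dependence on $N$.* Apply (5.4) to the four metrics $\gamma_{00},\gamma_{10},\gamma_{01},\gamma_{11}$ of Section 4.2. They differ by conformal changes with disjoint supports. The integrals of the $I_k$ are additive under such changes. By Polyakov's formula, so is $\log(\det\Delta/\mathrm{Area})$.

Equation (4.2) therefore becomes
$$C_{N+2}-2C_{N+1}+C_N=O(N^{-j-1}).$$
Summing twice gives $C_N=\kappa_{\beta,g}N+c_{\beta,g}+O(N^{1-j})$. Since $j$ is arbitrary, this and (5.3) prove (0.2), with $\kappa_{\beta,g}$ in place of $\kappa_\beta$.

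*Step 3: $\kappa_{\beta,g}$ is independent of $g$.* Let $X,X'$ be surfaces of any two genera, with metrics of area one. Fix $\epsilon>0$. Cut both surfaces into finitely many pieces with piecewise smooth boundary, each inside an area-preserving chart of distortion at most $1+\epsilon$.

Fill the pieces with squares of side $N^{-1/4}$, and match equal numbers of squares on the two surfaces. This covers all but an area $O(N^{-1/4})$. Extend the matching to a measure-preserving bijection $T:X\to X'$, modulo null sets.

Change variables by $T$ in $Y'_N$ and apply Jensen's inequality under $\mathbf P$. We have $\rho_1=N+O(N^{-1})$, both Green functions have zero mean, and $\int\rho_2^T(x,\cdot)\sigma=-\rho_1(x)$. Hence
$$\log\frac{Y_N'}{Y_N}\ge-\frac\beta2\iint\Big(G'(Tx,Ty)-R'(Tx)-G(x,y)+R(x)\Big)\rho_2^T\,\sigma^{\otimes2}-o(1).$$

By Proposition 4.4, $|\rho_2^T|\le CN^2$ and $\int|\rho_2^T(x,\cdot)|\sigma\le CN$. If the ball of radius $r_N$ about $x$ lies in a matched square, the bracket is $O(\epsilon+r_N)$ on that ball.

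The other points $x$ occupy an area $O(N^{-3/20})$. For each of them the inner integral is $O(N\log N)$, because the Green functions have logarithmic singularities and $T$ preserves measure.

Thus $\kappa_{\beta,g'}\ge\kappa_{\beta,g}-C\epsilon$. Let $\epsilon\to0$ and exchange the two surfaces. ∎

### 5.3 Proof of Theorem 0.1

Write $N=N_p$ and $\ell=\deg L$. Let $\gamma$ be the conformal metric with area form $\sigma=\omega^X/\ell$. Apply Lemma 1.1 to $M=L^p\otimes E$. The function $w$ can be chosen independent of $p$, because
$$dd^cw=(\deg E+1-g)\,\sigma-\tfrac12c_1(TX,\gamma)-c_1(E,h^E).$$
There is thus a constant $C_p$, independent of $\beta$, such that
$$Z_{\beta,p}=C_p^\beta\Big(\frac\ell{2\pi}\Big)^NY_N(\gamma,\beta w)\;\mathbf E\|\vartheta(A)\|^{2\beta}.$$

Form $\log Z_{3,p}-3\log Z_{1,p}$. The constant $C_p$ cancels. So do the two leading terms of (4.6), which are linear in $\beta$ when $f=\beta w$. Now use (1.1), Theorem 0.2, (5.3), and Lemma 4.1 with $\theta=\vartheta^\beta$. Setting $\kappa=\kappa_3-3\kappa_1+2\log2\pi$, we obtain
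$$\begin{aligned}\log Z_{3,p}-3\log Z_{1,p}={}&\Big(2N+\frac\chi6\Big)\log\frac N\ell+\kappa N-\log\det\Delta_{\ell\gamma}+\log\ell\\&+\log\frac{\int_J\|\vartheta\|^6}{(\int_J\|\vartheta\|^2)^3}+c_{3,g}-3c_{1,g}+O(N^{-1}).\end{aligned}$$
The remainder has a complete expansion in powers of $N^{-1}$.

The Kodaira Laplacian on functions is a fixed multiple of $\Delta_{\ell\gamma}$. So $-\log\det\Delta_{\ell\gamma}$ differs from $2\tau(\omega^X)$ by a constant depending only on $g$. Finally, $N=p\ell+\deg E+\chi/2$ gives
$$2N\log\frac N\ell=2N\log p+2\deg E+\chi+O(p^{-1}).$$
Adding three times (0.1), and collecting in $c_g$ the terms that depend only on the genus, yields the theorem. ∎
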